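\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage{hyperref}
\hypersetup{colorlinks=true,citecolor=blue,linkcolor=blue}

\def\R{{\mathbb{R}}}
\def\F{{\mathbb{F}}}
\def\eps{{\varepsilon}}
\DeclareMathOperator*{\E}{{\bf E}}
\DeclareMathOperator{\Var}{{\bf Var}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\spar}{\mathsf{spar}}
\newcommand{\de}{\mathsf{d}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title{A near-optimal linear sketch for bounded Fourier-sparse functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{titlepage}
\maketitle
\begin{abstract}
We show that every function $f:\F_2^n\to[-1,1]$ with $s$ nonzero Fourier coefficients can be estimated, at every input, from $s^{1/2+o(1)}$ randomized non-adaptive parity queries.
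Consequently a Boolean function of approximate Fourier sparsity $s$ has randomized parity decision trees, and its XOR function has randomized communication protocols, of cost $s^{1/2+o(1)}$.
The previous bound was linear in $s$.
The exponent $1/2$ is optimal for non-adaptive queries and for one-way communication.
\end{abstract}
\thispagestyle{empty}
\end{titlepage}

\section{Introduction}

Let $F:\F_2^n\to\{-1,1\}$ be a Boolean function, and write $F=\sum_\alpha \hat F(\alpha)\chi_\alpha$, where $\chi_\alpha(x)=(-1)^{\langle\alpha,x\rangle}$.
The number of nonzero terms is the \emph{Fourier sparsity} of $F$.
A theorem of Sanyal~\cite{San19} says that if the sparsity is $s$, then $F(x)$ is determined by $O(\sqrt s\log s)$ fixed parities of $x$.
We study the randomized counterpart of this theorem.
The \emph{approximate sparsity} $\spar_{1/3}(F)$ is the least sparsity of a real function that is within $1/3$ of $F$ at every point.
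How many parities must a randomized algorithm read to compute a function of approximate sparsity $s$?

The answer also bounds the communication complexity of the \emph{XOR function} $F(x+y)$.
The rank of this matrix is the sparsity of $F$, and approximate sparsity is the Fourier analogue of approximate rank.
The log-approximate-rank conjecture~\cite{LS09} predicted that randomized communication is polylogarithmic in the approximate rank.
Chattopadhyay, Mande and Sherif~\cite{CMS20} refuted it with an XOR function that needs $\Omega(s^{1/4})$ bits.
Chattopadhyay, Garg and Sherif~\cite{CGS21} then found functions that need $\Omega(s^{1/3})$ parity queries.
So the worst-case cost is a power of $s$.
To our knowledge, no upper bound in terms of $s$ better than the trivial $O(s)$ was known in either model.

\subsection{Our Contribution}

We prove the square-root bound, up to a factor $s^{o(1)}$, for all bounded functions.

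\begin{theorem}[Informal]\label{thm:informal}
Let $f:\F_2^n\to[-1,1]$ have Fourier sparsity $s\ge4$, and let $\eps\in(0,1)$.
There is a randomized algorithm (Algorithm~\ref{alg:main}) that makes
\[
\eps^{-2}\sqrt s\cdot 2^{O(\sqrt{\log s\,\log\log s})}
\]
non-adaptive parity queries and, for every input $x$, outputs $f(x)\pm\eps$ with probability at least $2/3$.
\end{theorem}

The hypothesis $|f|\le1$ cannot be weakened to $\E f^2\le1$.
Indeed, estimating $s^{-1/2}\sum_{i=1}^s(-1)^{x_i}$ to a small constant error solves the Gap Hamming problem, and so needs $\Omega(s)$ queries~\cite{CR12}.
For Boolean functions we obtain the following.

\begin{theorem}\label{thm:boolean}
Let $F:\F_2^n\to\{-1,1\}$ satisfy $\spar_{1/3}(F)\le s$.
Then $F$ has a randomized non-adaptive parity decision tree of depth $s^{1/2+o(1)}$, and $F(x+y)$ has a public-coin simultaneous-message protocol of cost $s^{1/2+o(1)}$.
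For every $s$ there is such an $F$ for which every randomized non-adaptive parity decision tree, and every randomized one-way protocol, has cost $\Omega(\sqrt s)$.
\end{theorem}

This determines the exponent for non-adaptive queries, simultaneous messages and one-way communication.
The upper bound also holds for adaptive queries and two-way communication, but we prove no matching lower bound there.
We count only queries and make no claim about running time.
The corresponding question for the approximate rank of a general matrix is not addressed here.

The algorithm adds up $W$ random frequencies of $f$, retains only their sum $Y$, and forms an importance sampling estimate of $f(x)$ conditioned on $Y$.
Plain sampling gives variance $s/W$.
We show that for bounded $f$ and suitable sampling rates, the conditioned estimate has variance about $s/W^2$ as long as $W\le\sqrt s$.
This estimate may involve all $s$ frequencies, so it cannot be evaluated directly.
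We therefore approximate it by resampling partial sums of $Y$ along a tree, and show that almost all of the resulting weight lies in a subspace of dimension $W\cdot s^{o(1)}$.

\subsection{Related Works}

A Boolean matrix of rank $r$ has deterministic communication complexity $O(\sqrt r\log r)$~\cite{Lov16}.
For XOR functions, a parity decision tree of this depth was constructed in~\cite{TWXZ13}.
For approximate rank $r$, G\'al and Syed~\cite{GS21} gave a classical protocol of cost $O(r)$ and an interactive quantum protocol of cost $O(\sqrt r\log r)$.

Randomized non-adaptive parity decision trees are also called linear sketches over $\F_2$.
They were studied systematically in~\cite{KMSY18}, and they capture XOR problems with many players~\cite{HLY19}.
The standard sketch samples $O(\|\hat f\|_1^2)$ frequencies in proportion to $|\hat f(\alpha)|$~\cite{BS92,Gro97}.
A bounded function can have $\|\hat f\|_1=\sqrt s$, and then this is no better than reading all $s$ parities.

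Several of our tools have precedents.
Reweighting by a variance score is the technique used to compute Lewis weights~\cite{CP15} and John ellipsoids~\cite{CCLY19}; as in the latter, we accumulate the iterates.
Testing an operator norm on vectors indexed by sums of many frequencies is the idea behind Kikuchi matrices~\cite{WEM19}.
The subspaces of Appendix~\ref{sec:dense} are those of the principal partition of a matroid~\cite{Fuj09}, and we use them for an estimate in the spirit of Chang's lemma~\cite{Cha02}.
Taking more samples at levels of higher variance is the principle of multilevel Monte Carlo~\cite{Gil08}.
Apart from textbook inequalities, the only outside result used in the upper bound is Edmonds' description of the matroid polytope.

\subsubsection{Relation with \cite{San19}}

Sanyal shows that the frequencies of a Boolean function span a space of dimension $O(\sqrt s\log s)$.
His proof uses the identity $F^2=1$ to find restrictions under which many frequencies merge.
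An approximating polynomial satisfies no such identity, and the conclusion itself fails for bounded functions: $\frac1s\sum_{i=1}^s(-1)^{x_i}$ has $s$ independent frequencies.
So the subspace has to be random.
We use boundedness in operator form: convolution with $\hat f$ is a contraction on $\ell_2$.

\section{Problem Formulation}\label{sec:problem}

Fix $f:\F_2^n\to[-1,1]$.
Let $S=\{\alpha:\hat f(\alpha)\ne0\}$, let $s=|S|$, and let $\Gamma$ be the span of $S$.
Parseval's identity gives $\sum_\alpha\hat f(\alpha)^2\le1$, and hence $\sum_\alpha|\hat f(\alpha)|\le\sqrt s$.
We write $\log$ for the binary logarithm.
For $w\in\R^S_{\ge0}$ we put $|w|=\sum_\alpha w_\alpha$, and inequalities between vectors are entrywise.

\begin{definition}\label{def:sketch}
A \emph{linear sketch of dimension $k$} chooses a random subspace $H\subseteq\F_2^n$ with $\dim H\le k$, independently of the input $x$.
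It then outputs a real number that depends only on its random choices and on $(\chi_\alpha(x))_{\alpha\in H}$.
It \emph{$\eps$-estimates} $f$ if, for every $x$, the output is within $\eps$ of $f(x)$ with probability at least $2/3$.
\end{definition}

Querying a basis of $H$ implements the sketch with $k$ non-adaptive parities.

Our estimators come from Poisson sums.
Given rates $w\in\R^S_{\ge0}$, let $N_\alpha$ be independent Poisson variables with means $w_\alpha$, and let $p_w$ be the law of
\[
Y=\sum_{\alpha\in S}N_\alpha\,\alpha\in\Gamma .
\]
Then $p_{w+w'}=p_w*p_{w'}$.
If all rates are positive, then $p_w$ is positive on $\Gamma$, and we define
\begin{equation}\label{eq:defs}
m_{w,\alpha}(y)=\frac{p_w(y+\alpha)}{p_w(y)},\qquad
T_{w,x}(y)=\sum_{\alpha\in S}\hat f(\alpha)\chi_\alpha(x)\,m_{w,\alpha}(y).
\end{equation}
With $Y\sim p_w$, we also define
\[
\sigma_\alpha(w)=\E\big[m_{w,\alpha}(Y)^2\big],\qquad V(w)=\max_x\Var\big[T_{w,x}(Y)\big].
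\]

\begin{lemma}[Properties of the ratios]\label{lem:ratio}
Let $w$ be positive, $Y\sim p_w$ and $\alpha\in S$.
\begin{enumerate}
\item[(a)] If $Z$ is independent of $Y$, then $\E[m_{w,\alpha}(Y)\,\Phi(Y,Z)]=\E[\Phi(Y+\alpha,Z)]$ for every bounded function $\Phi$.
In particular $\E[T_{w,x}(Y)]=f(x)$.
\item[(b)] If $w'\ge w$ and $Y'=Y+Z$, with $Z\sim p_{w'-w}$ independent of $Y$, then $m_{w',\alpha}(Y')=\E[m_{w,\alpha}(Y)\mid Y']$.
\item[(c)] $\E[N_\alpha\mid Y]=w_\alpha m_{w,\alpha}(Y)$.
\item[(d)] $\tanh w_\alpha\le m_{w,\alpha}(y)\le\coth w_\alpha$ for all $y\in\Gamma$.
\item[(e)] $\sigma_\alpha(w)=\E[1/m_{w,\alpha}(Y)]$, and $\sum_{\alpha\in S}\hat f(\alpha)^2\sigma_\alpha(w)\le1+V(w)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is the substitution $y\mapsto y+\alpha$, which is an involution of $\Gamma$.
By (a), both $m_{w',\alpha}(Y')\Phi(Y')$ and $m_{w,\alpha}(Y)\Phi(Y')$ have mean $\E[\Phi(Y'+\alpha)]$ for every $\Phi$.
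This proves (b).
Part (c) follows in the same way from the Poisson identity
\begin{equation}\label{eq:poisson}
\E[N_\alpha\Phi(Y)]=w_\alpha\E[\Phi(Y+\alpha)].
\end{equation}

For (d), note that $t=\tanh w_\alpha$ is the ratio of the probabilities that $N_\alpha$ is odd and even.
If $r$ is the law of $Y-N_\alpha\alpha$, then
\[
m_{w,\alpha}(y)=\frac{r(y+\alpha)+t\,r(y)}{r(y)+t\,r(y+\alpha)}\in[t,1/t].
\]

For (e), part (a) gives $\sigma_\alpha(w)=\E[m_{w,\alpha}(Y+\alpha)]=\E[1/m_{w,\alpha}(Y)]$.
By Parseval's identity, $\sum_\alpha\hat f(\alpha)^2\sigma_\alpha(w)$ is the average over $x$ of $\E[T_{w,x}(Y)^2]$.
Each term of this average is at most $f(x)^2+V(w)\le1+V(w)$.
\end{proof}

\section{Main Algorithm}\label{sec:main}

If $s$ is bounded by a constant, or if $\eps<s^{-1/4}$, then querying all of $S$ already meets the bound of Theorem~\ref{thm:informal}.
So from now on, including the appendices, $s$ exceeds a sufficiently large absolute constant and $s^{-1/4}\le\eps<1$.
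Set
\begin{equation}\label{eq:params}
K=2^{\lceil\sqrt{\log s\,\log\log s}\,\rceil},\qquad L=4K,\qquad
J=\min\big\{j\in\mathbb N: L^j\ge K^6\sqrt s/\eps^2\big\}.
\end{equation}
We will use repeatedly that $K$ is larger than any fixed power of $\log s$ and smaller than any fixed positive power of $s$.
In particular,
\begin{equation}\label{eq:LJ}
L^J\le4K^7\sqrt s/\eps^2\le s^2,\qquad J\le\frac{2\log s}{\log K}.
\end{equation}

Algorithm~\ref{alg:main} attaches a subspace $H_w(y)$ to each sampled sum $y$.
These subspaces are supplied by the next lemma, which is proved in Appendix~\ref{sec:proof-subspaces}.
It depends on the set $S$ but not on the coefficients of $f$.

\begin{lemma}[Local subspaces]\label{lem:subspaces}
Let $w$ be positive with $|w|\ge1$.
There are subspaces $H_w(y)\subseteq\Gamma$, one for each $y\in\Gamma$, and a vector $\omega\in\R^S_{\ge0}$ with $|\omega|\le K^6|w|$, such that:
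\begin{enumerate}
\item[(i)] for every $\alpha\in S$, $\ \Pr_{Y\sim p_w}[\alpha\notin H_w(Y+\alpha)]\le12/K$;
\item[(ii)] for every $y\in\Gamma$ and every subspace $U\subseteq\Gamma$,
\[
\dim(H_w(y)+U)-\dim U\le\sum_{\alpha\in S\setminus U}\omega_\alpha\, m_{w,\alpha}(y).
\]
\end{enumerate}
\end{lemma}

The algorithm also builds increasing rates $w^{(0)},\dots,w^{(J)}$, which satisfy
\begin{equation}\label{eq:nested}
|w^{(i)}|=L^i,\qquad w^{(i+1)}\ge Kw^{(i)}.
\end{equation}
Let $Y_0,\dots,Y_J$ be the process with independent increments given by $Y_0\sim p_{w^{(0)}}$ and $Y_i-Y_{i-1}\sim p_{w^{(i)}-w^{(i-1)}}$.
We abbreviate $H_{w^{(i)}}$ to $H_i$, and $m_{w^{(i)},\alpha}$ to $m_{i,\alpha}$.

\begin{algorithm}[!t]
\KwIn{$f:\F_2^n\to[-1,1]$ with Fourier support $S$, an accuracy $\eps$, and parity query access to $x$.}
\KwResult{An estimate of $f(x)$.}
Set $w^{(0)}_\alpha=1/s$ for all $\alpha\in S$.\\
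\For{$i=0,\dots,J-1$}{
Let $q^{(i)}$ be the probability vector on $S$ proportional to $|\hat f(\alpha)|\sqrt{\sigma_\alpha(w^{(i)})}$.\\
$w^{(i+1)}=2K\big(w^{(i)}+L^iq^{(i)}\big)$.
}
Create a root at level $J$ with a label drawn from $p_{w^{(J)}}$.\\
\For{$i=J,\dots,1$}{
Give each node $v$ at level $i$, with label $y_v$, exactly $L^2$ children at level $i-1$.\\
Draw their labels independently from the law of $Y_{i-1}$ given $Y_i=y_v$.
}
$H=\sum_{i=0}^J\ \sum_{v\text{ at level }i}H_i(y_v)$.\\
\lIf{$\dim H>K^{20}\sqrt s/\eps^2$}{\Return $0$}
Query a basis of $H$.\\
\Return $Z=L^{-2J}\sum_{v\text{ at level }0}\ \sum_{\alpha\in S\cap H}\hat f(\alpha)\chi_\alpha(x)\,m_{0,\alpha}(y_v)$.
\caption{Linear sketch for a bounded Fourier-sparse function}\label{alg:main}
\end{algorithm}

Level $i$ of the tree has $n_i=L^{2(J-i)}$ nodes.
The process $(Y_i)$ is a Markov chain, so the labels along any path from the root to a leaf have the law of $(Y_J,\dots,Y_0)$.

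\begin{theorem}[Main Result]\label{thm:main}
Algorithm~\ref{alg:main} is a linear sketch of dimension at most $K^{20}\sqrt s/\eps^2$.
For every $x$, its output is within $\eps$ of $f(x)$ with probability at least $1-7/K$.
\end{theorem}

Theorem~\ref{thm:informal} follows by substituting the value of $K$.
We deduce Theorem~\ref{thm:boolean} before turning to the analysis.

\begin{proof}[Proof of Theorem~\ref{thm:boolean}]
Let $P$ have sparsity at most $s$ and satisfy $\|P-F\|_\infty\le1/3$.
Then $f=\frac34P$ takes values in $[-1,1]$, and $f(x)F(x)\ge1/2$ for all $x$.
So the sign of a $\frac14$-estimate of $f(x)$ is $F(x)$.
For the protocol, the players choose $H$ with public coins and send the parities of their own inputs on a basis of $H$.
The referee adds the two messages and obtains the sketch of $x+y$.

For the lower bound, let $M=2^k$ be the largest power of two with $M^2\le s$.
Consider the addressing function $F(a,z)=(-1)^{z_a}$, where $a\in\F_2^k$ and $z\in\F_2^M$.
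It is a sum of $M$ terms $\one[a=b](-1)^{z_b}$, each of sparsity $M$, so its sparsity is at most $s$.
On inputs $(0,z)$ and $(a,0)$, its XOR function is the Index problem on $M$ bits, which has randomized one-way complexity $\Omega(M)$~\cite{KNR99}.
Any non-adaptive parity decision tree gives a one-way protocol of the same cost.
\end{proof}

The proof of Theorem~\ref{thm:main} needs two more lemmas.
The first is where the assumption $|f|\le1$ does its main work, and it is proved in Appendix~\ref{sec:proof-variance}.

\begin{lemma}[Variance]\label{lem:variance}
Let $z_i=\sqrt s/L^i$.
Then $V(w^{(i)})\le K^3(z_i+z_i^2)$ for $0\le i\le J$.
\end{lemma}

The second says that the failure probabilities in Lemma~\ref{lem:subspaces}(i) nearly multiply along a path, although the labels on the path are dependent.

\begin{lemma}[Telescoping]\label{lem:telescoping}
Let $\tau=\lceil10\log s\rceil$.
For $\alpha\in S$ and $0\le i\le J+1$, put
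\[
e_i(\alpha)=\Pr\big[\alpha\notin H_k(Y_k+\alpha)\text{ for all }k\text{ with }i\le k\le J\big].
\]
Then $e_i(\alpha)\le(\tau/K)^{J+1-i}+2s^{-10}$.
\end{lemma}
\begin{proof}
Fix $\alpha$, and let $B_k=\{y:\alpha\notin H_k(y+\alpha)\}$.
We have $e_{J+1}=1$, and Lemma~\ref{lem:subspaces}(i) gives $e_J\le12/K\le\tau/K$.

Now let $i<J$, and put $g(y)=\Pr[Y_k\in B_k\text{ for all }k\ge i+1\mid Y_{i+1}=y]$.
Then $0\le g\le1$ and $\E[g(Y_{i+1})]=e_{i+1}$.
By the Markov property, $e_i=\E[\one_{B_i}(Y_i)\,g(Y_{i+1})]$.

By~\eqref{eq:nested}, we can write a sample of $p_{w^{(i+1)}}$ as $Y'=Y^{(1)}+\dots+Y^{(K)}+Y''$, with independent summands and $Y^{(l)}\sim p_{w^{(i)}}$.
Each pair $(Y^{(l)},Y')$ has the law of $(Y_i,Y_{i+1})$.
So if $X$ is the number of indices $l$ with $Y^{(l)}\in B_i$, then
\[
Ke_i=\E[X\,g(Y')]\le\tau\,e_{i+1}+K\Pr[X\ge\tau].
\]
By Lemma~\ref{lem:subspaces}(i),
\[
\Pr[X\ge\tau]\le\binom K\tau\Big(\frac{12}K\Big)^\tau\le\frac{12^\tau}{\tau!}\le2^{-\tau}\le s^{-10}.
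\]
Hence $e_i\le(\tau/K)e_{i+1}+s^{-10}$.
Since $\tau/K\le1/2$, downward induction on $i$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The subspace $H$ does not depend on $x$, and the dimension bound is enforced by the algorithm.
We will bound the expected dimension of $H$ and the expected error of $Z$, where $Z$ is defined by the last line of the algorithm whether or not the dimension test is passed.

We start with two preliminary facts.
First, \eqref{eq:LJ} and $\log(4\tau)\le2\log\log s$ give
\begin{equation}\label{eq:loss}
(4\tau)^J\le2^{4\log s\,\log\log s/\log K}\le K^4 .
\end{equation}
Second, shifting $Y_i$ by $\alpha$ while keeping the later increments fixed shifts all of $Y_i,\dots,Y_J$ by $\alpha$.
So Lemma~\ref{lem:ratio}(a) gives, for $j\in\{i,i+1\}$,
\begin{equation}\label{eq:shift}
\E\Big[m_{i,\alpha}(Y_i)\,\one\big[\alpha\notin H_k(Y_k)\text{ for all }k\text{ with }j\le k\le J\big]\Big]=e_j(\alpha).
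\end{equation}

\emph{Dimension.}
For a node $v$ at level $i$, let $U_v$ be the sum of the subspaces attached to its strict ancestors.
Add the subspaces to $H$ one at a time, ancestors first.
When we reach $v$, the current subspace contains $U_v$, so its dimension grows by at most $\dim(H_i(y_v)+U_v)-\dim U_v$.
By Lemma~\ref{lem:subspaces}(ii) and~\eqref{eq:shift}, this quantity has expectation at most $K^6L^i\max_\alpha e_{i+1}(\alpha)$.
Therefore
\begin{align*}
\E[\dim H]
&\le\sum_{i=0}^JL^{2(J-i)}\,K^6L^i\big((\tau/K)^{J-i}+2s^{-10}\big)&&\text{by Lemma~\ref{lem:telescoping}}\\
&=K^6L^J\sum_{i=0}^J\big((4\tau)^{J-i}+2L^{J-i}s^{-10}\big)&&\text{because }L=4K\\
&\le2(J+1)K^{10}L^J&&\text{by \eqref{eq:LJ} and \eqref{eq:loss}}\\
&\le4K^{19}\sqrt s/\eps^2&&\text{by \eqref{eq:LJ}.}
\end{align*}
By Markov's inequality, the dimension test fails with probability at most $4/K$.

\emph{Sampling error.}
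Fix $x$, and let $A_i$ be the average of $T_{w^{(i)},x}(y_v)$ over the nodes $v$ at level $i$.
By Lemma~\ref{lem:ratio}(a) and (b), the sequence $A_J,A_{J-1},\dots,A_0$ is a martingale with mean $f(x)$.
Given the labels above level $i$, the $n_i$ labels at level $i$ are independent.
So the step to $A_i$ has variance at most $V(w^{(i)})/n_i$, and the same bound holds for the variance of $A_J$.
We have $z_i=L^{J-i}z_J$ and $z_J\le\eps^2/K^6\le1$.
Lemma~\ref{lem:variance} now gives
\[
\E\big[(A_0-f(x))^2\big]\le\sum_{i=0}^J\frac{K^3(z_i+z_i^2)}{L^{2(J-i)}}\le2(J+1)K^3z_J\le\frac{\eps^2}{K^2}.
\]

\emph{Omitted frequencies.}
The difference $A_0-Z$ consists of the terms with $\alpha\notin H$.
Such an $\alpha$ lies outside every subspace on every path from the root to a leaf.
By~\eqref{eq:shift} with $i=j=0$, Lemma~\ref{lem:telescoping} and~\eqref{eq:loss},
\[
\E|A_0-Z|\le\sum_\alpha|\hat f(\alpha)|\,e_0(\alpha)
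\le\sqrt s\Big(\frac{(4\tau)^J}{L^J}+2s^{-10}\Big)
\le K^4z_J+2s^{-9}\le\frac{2\eps}K .
\]

Altogether $\E|Z-f(x)|\le3\eps/K$, so $|Z-f(x)|>\eps$ with probability at most $3/K$.
A union bound with the dimension test completes the proof.
\end{proof}

\begin{thebibliography}{TWXZ13}

\bibitem[BS92]{BS92}
Jehoshua Bruck and Roman Smolensky.
\newblock Polynomial threshold functions, $AC^0$ functions, and spectral norms.
\newblock {\em SIAM Journal on Computing}, 21(1):33--42, 1992.

\bibitem[CCLY19]{CCLY19}
Michael~B. Cohen, Ben Cousins, Yin~Tat Lee, and Xin Yang.
\newblock A near-optimal algorithm for approximating the {J}ohn ellipsoid.
\newblock In {\em COLT}, 2019.

\bibitem[CGS21]{CGS21}
Arkadev Chattopadhyay, Ankit Garg, and Suhail Sherif.
\newblock Towards stronger counterexamples to the log-approximate-rank conjecture.
\newblock In {\em FSTTCS}, 2021.

\bibitem[Cha02]{Cha02}
Mei-Chu Chang.
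\newblock A polynomial bound in {F}reiman's theorem.
\newblock {\em Duke Mathematical Journal}, 113(3):399--419, 2002.

\bibitem[CMS20]{CMS20}
Arkadev Chattopadhyay, Nikhil~S. Mande, and Suhail Sherif.
\newblock The log-approximate-rank conjecture is false.
\newblock {\em Journal of the ACM}, 67(4), 2020.

\bibitem[CP15]{CP15}
Michael~B. Cohen and Richard Peng.
\newblock $\ell_p$ row sampling by {L}ewis weights.
\newblock In {\em STOC}, 2015.

\bibitem[CR12]{CR12}
Amit Chakrabarti and Oded Regev.
\newblock An optimal lower bound on the communication complexity of {G}ap-{H}amming-{D}istance.
\newblock {\em SIAM Journal on Computing}, 41(5):1299--1317, 2012.

\bibitem[Edm70]{Edm70}
Jack Edmonds.
\newblock Submodular functions, matroids, and certain polyhedra.
\newblock In {\em Combinatorial Structures and Their Applications}, pages 69--87. Gordon and Breach, 1970.

\bibitem[Fuj09]{Fuj09}
Satoru Fujishige.
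\newblock Theory of principal partitions revisited.
\newblock In {\em Research Trends in Combinatorial Optimization}. Springer, 2009.

\bibitem[Gil08]{Gil08}
Michael~B. Giles.
\newblock Multilevel {M}onte {C}arlo path simulation.
\newblock {\em Operations Research}, 56(3):607--617, 2008.

\bibitem[Gro97]{Gro97}
Vince Grolmusz.
\newblock On the power of circuits with gates of low $L_1$ norms.
\newblock {\em Theoretical Computer Science}, 188:117--128, 1997.

\bibitem[GS21]{GS21}
Anna G\'al and Ridwan Syed.
\newblock Upper bounds on communication in terms of approximate rank.
\newblock In {\em CSR}, 2021.

\bibitem[HLY19]{HLY19}
Kaave Hosseini, Shachar Lovett, and Grigory Yaroslavtsev.
\newblock Optimality of linear sketching under modular updates.
\newblock In {\em CCC}, 2019.

\bibitem[KMSY18]{KMSY18}
Sampath Kannan, Elchanan Mossel, Swagato Sanyal, and Grigory Yaroslavtsev.
\newblock Linear sketching over $\mathbb F_2$.
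\newblock In {\em CCC}, 2018.

\bibitem[KNR99]{KNR99}
Ilan Kremer, Noam Nisan, and Dana Ron.
\newblock On randomized one-round communication complexity.
\newblock {\em Computational Complexity}, 8(1):21--49, 1999.

\bibitem[Lov16]{Lov16}
Shachar Lovett.
\newblock Communication is bounded by root of rank.
\newblock {\em Journal of the ACM}, 63(1), 2016.

\bibitem[LS09]{LS09}
Troy Lee and Adi Shraibman.
\newblock Lower bounds in communication complexity.
\newblock {\em Foundations and Trends in Theoretical Computer Science}, 3(4), 2009.

\bibitem[San19]{San19}
Swagato Sanyal.
\newblock Fourier sparsity and dimension.
\newblock {\em Theory of Computing}, 15(11):1--13, 2019.

\bibitem[TWXZ13]{TWXZ13}
Hing~Yin Tsang, Chung~Hoi Wong, Ning Xie, and Shengyu Zhang.
\newblock Fourier sparsity, spectral norm, and the log-rank conjecture.
\newblock In {\em FOCS}, 2013.

\bibitem[WEM19]{WEM19}
Alexander~S. Wein, Ahmed El~Alaoui, and Cristopher Moore.
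\newblock The {K}ikuchi hierarchy and tensor {PCA}.
\newblock In {\em FOCS}, 2019.

\end{thebibliography}

\appendix

\section{Preliminaries}\label{sec:prelim}

For $\rho:\Gamma\to\R$ we write $\nabla_\alpha\rho(y)=\rho(y+\alpha)-\rho(y)$.
For $\nu\in\R^S_{\ge0}$ and $A\subseteq\Gamma$ we write $\nu(A)=\sum_{\alpha\in S\cap A}\nu_\alpha$.

\subsection{Smoothing by a Poisson Sum}

\begin{lemma}[Reverse Poincar\'e inequality]\label{lem:reverse}
Let $u$ be positive, let $Y,Y'\sim p_u$ be independent, and let $\phi:\Gamma\to\R$.
Put $\rho(y)=\E[\phi(y+Y')]$.
Then
\[
\sum_{\alpha\in S}u_\alpha\E\big[(\nabla_\alpha\rho(Y))^2\big]\le\Var[\phi(Y+Y')].
\]
\end{lemma}
\begin{proof}
Let $N'_\alpha$ be the Poisson variables defining $Y'$.
The variables $(N'_\alpha-u_\alpha)/\sqrt{u_\alpha}$ are orthonormal and centered.
By~\eqref{eq:poisson}, their inner products with $\phi(y+Y')$ are $\sqrt{u_\alpha}\,\nabla_\alpha\rho(y)$.
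Bessel's inequality gives $\sum_\alpha u_\alpha(\nabla_\alpha\rho(y))^2\le\Var[\phi(y+Y')]$.
Now average over $y=Y$ and use the law of total variance.
\end{proof}

\subsection{The Matroid Polytope}

\begin{theorem}[Edmonds~\cite{Edm70}]\label{thm:edmonds}
Let a matroid on a finite set $E$ have rank function $\mathrm{rk}$.
Suppose $a\in\R^E_{\ge0}$ satisfies $\sum_{e\in A}a_e\le\mathrm{rk}(A)$ for every $A\subseteq E$.
Then $a$ is a convex combination of indicator vectors of independent sets.
\end{theorem}

\subsection{From Averages to Every Frequency}

\begin{lemma}[Halving]\label{lem:halving}
Let $\beta>0$.
Suppose that to each probability vector $q$ on $S$ we can associate numbers $b^q_\alpha\ge0$ with $\sum_\alpha q_\alpha b^q_\alpha\le\beta$.
Then there is a family $Q$ of at most $1+\log s$ probability vectors such that every $\alpha\in S$ has $b^q_\alpha\le2\beta$ for some $q\in Q$.
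\end{lemma}
\begin{proof}
Let $q$ be uniform on the elements that are not yet covered.
By Markov's inequality, at least half of them satisfy $b^q_\alpha\le2\beta$.
Add $q$ to $Q$ and repeat.
\end{proof}

\section{Proof of Lemma~\ref{lem:variance}}\label{sec:proof-variance}

We first bound the variance under the assumption that the ratios $m_{u,\alpha}$ are rarely small.
We then show that the update in Algorithm~\ref{alg:main} guarantees this assumption.

\begin{lemma}[Boundedness controls variance]\label{lem:gauge}
Let $u_\alpha\ge1/s$ for all $\alpha$, and let $\kappa>0$ and $\beta\ge0$.
Suppose that for every $\alpha\in S$,
\[
\Pr_{Y\sim p_u}\Big[\,|\hat f(\alpha)|>\kappa\,u_\alpha\sqrt{m_{u,\alpha}(Y)}\,\Big]\le\beta .
\]
Then $V(2u)\le C\kappa\log s+8s\beta$, where $C$ is an absolute constant.
\end{lemma}
\begin{proof}
Fix $x$ and put $c_\alpha=\hat f(\alpha)\chi_\alpha(x)$.
Let $Y,Y'\sim p_u$ be independent, and let $\phi=T_{2u,x}$.
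We must bound $\mathcal V=\Var[\phi(Y+Y')]$, and we may assume $\mathcal V>0$.
Put $\rho(y)=\E[\phi(y+Y')]$ and $D_\alpha=\nabla_\alpha\rho(Y)$.
Expand one factor of $\phi^2$ by~\eqref{eq:defs}, and apply Lemma~\ref{lem:ratio}(a) with rates $2u$.
Together with Lemma~\ref{lem:reverse}, this gives
\begin{equation}\label{eq:two}
\mathcal V=\sum_\alpha c_\alpha\E[D_\alpha],\qquad \sum_\alpha u_\alpha\E[D_\alpha^2]\le\mathcal V .
\end{equation}

\emph{An operator bound.}
Consider the operator $(\mathcal A\varphi)(y)=\sum_\alpha c_\alpha\varphi(y+\alpha)$ on $\ell_2(\Gamma)$.
It is diagonal in the basis of characters, and its eigenvalues are values of $f$.
Hence $\|\mathcal A\|\le1$.

Let $\psi=\sqrt{p_u}$, which is a unit vector, and let
\[
v_\alpha=\tfrac12\ln m_{u,\alpha}(Y)=\nabla_\alpha(\ln\psi)(Y).
\]
For real $t$ and $\theta$, the vector $\varphi=\psi\,e^{\mathrm i(t\ln\psi+\theta\rho)}$ also has norm one.
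So $|\langle\varphi,\mathcal A\varphi\rangle|\le1$, which reads
\begin{equation}\label{eq:phase}
\Big|\sum_\alpha c_\alpha\E\big[e^{v_\alpha}\,e^{\mathrm itv_\alpha}\,e^{\mathrm i\theta D_\alpha}\big]\Big|\le1 .
\end{equation}

\emph{Localizing in $v_\alpha$.}
Let $b(r)=\max(0,1-|r|)$, so that $\sum_{k\in\mathbb Z}b(r-k)=1$.
The function $e^{-r}b(r)$ is Lipschitz and compactly supported.
Its Fourier transform is therefore integrable, and we can write $e^{-r}b(r)=\int g(t)e^{\mathrm itr}\de t$, where $C_0=\int|g|$ is an absolute constant.
Thus
\[
b(v-k)=e^{-k}\int g(t)e^{-\mathrm itk}\;e^{v}e^{\mathrm itv}\,\de t .
\]
Integrate the sum in~\eqref{eq:phase} against $e^{-k}g(t)e^{-\mathrm itk}$ and take imaginary parts.
For every integer $k$ and real $\theta$, we get
\begin{equation}\label{eq:bucket}
\Big|\sum_\alpha c_\alpha\E\big[b(v_\alpha-k)\sin(\theta D_\alpha)\big]\Big|\le C_0e^{-k}.
\end{equation}
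By Lemma~\ref{lem:ratio}(d), $|v_\alpha|\le\frac12\ln\coth(1/s)\le\frac12\ln(2s)$.
So only $\ell\le2\log s$ values of $k$ contribute.

Let $\theta_0>0$ be a parameter, and put $\theta_k=\theta_0e^{-k}$.
Apply~\eqref{eq:bucket} with $\theta=\theta_k$, divide by $\theta_k$, and sum over $k$.
Comparing with~\eqref{eq:two} and using $|r-\sin r|\le\min(r^2,2|r|)$, we obtain
\begin{equation}\label{eq:sum}
\mathcal V\le\frac{C_0\ell}{\theta_0}+\sum_\alpha|c_\alpha|\E\Big[\sum_kb(v_\alpha-k)\min\big(\theta_kD_\alpha^2,\,2|D_\alpha|\big)\Big].
\end{equation}

\emph{The error term.}
Let $G_\alpha$ be the event $|c_\alpha|\le\kappa u_\alpha e^{v_\alpha}$.
By assumption, it fails with probability at most $\beta$.
If $G_\alpha$ holds and $b(v_\alpha-k)>0$, then $|c_\alpha|\theta_k\le e\,\theta_0\kappa u_\alpha$.
By~\eqref{eq:two}, these events contribute at most $e\,\theta_0\kappa\mathcal V$ to~\eqref{eq:sum}.
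By Cauchy--Schwarz, their complements contribute at most
\[
2\sum_\alpha|c_\alpha|\E\big[\one_{G_\alpha^c}|D_\alpha|\big]
\le2\Big(\sum_\alpha\frac{\beta c_\alpha^2}{u_\alpha}\Big)^{1/2}\mathcal V^{1/2}
\le2\sqrt{s\beta\mathcal V}.
\]
Choosing $\theta_0=\sqrt{C_0\ell/(e\kappa\mathcal V)}$ gives
$\mathcal V\le2\sqrt{eC_0\ell\kappa\mathcal V}+2\sqrt{s\beta\mathcal V}$.
Hence $\mathcal V\le8eC_0\ell\kappa+8s\beta$.
\end{proof}

\begin{lemma}[Lower tail of the ratios]\label{lem:tail}
Let $w$ be positive and $u\ge Kw$.
Then for every $\alpha\in S$,
\[
\Pr_{Y\sim p_u}\Big[m_{u,\alpha}(Y)<\frac1{16\,\sigma_\alpha(w)}\Big]\le2e^{-K/8}.
\]
\end{lemma}
\begin{proof}
Write $Y=Y^{(1)}+\dots+Y^{(K)}+Y''$, with independent summands and $Y^{(l)}\sim p_w$.
Let $\sigma=\sigma_\alpha(w)$.
By Lemma~\ref{lem:ratio}(e) and Markov's inequality, each $l$ satisfies $m_{w,\alpha}(Y^{(l)})\ge1/(4\sigma)$ with probability at least $3/4$.
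Let $G$ be the event that at least half of the indices do so.
Hoeffding's inequality gives $\Pr[G^c]\le e^{-K/8}$.
By Lemma~\ref{lem:ratio}(b),
\[
m_{u,\alpha}(Y)=\E\Big[\frac1K\sum_{l=1}^Km_{w,\alpha}(Y^{(l)})\,\Big|\,Y\Big]\ge\frac{\Pr[G\mid Y]}{8\sigma}.
\]
Finally, Markov's inequality shows that $\Pr[G\mid Y]<1/2$ with probability at most $2e^{-K/8}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:variance}]
Write $V_i=V(w^{(i)})$ and use induction on $i$.
By Lemma~\ref{lem:ratio}(c), $T_{w^{(0)},x}(Y)$ is the conditional expectation of $s\sum_\alpha\hat f(\alpha)\chi_\alpha(x)N_\alpha$ given $Y$.
Hence $V_0\le s\sum_\alpha\hat f(\alpha)^2\le s=z_0^2$.

Now let $i<J$, and put $u=w^{(i+1)}/2=Kw^{(i)}+KL^iq^{(i)}$.
By Cauchy--Schwarz and Lemma~\ref{lem:ratio}(e),
\[
\sum_\alpha|\hat f(\alpha)|\sqrt{\sigma_\alpha(w^{(i)})}\le\sqrt{s(1+V_i)}.
\]
Since $u\ge KL^iq^{(i)}$ and $KL^i=L^{i+1}/4$, it follows that
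\[
|\hat f(\alpha)|\sqrt{\sigma_\alpha(w^{(i)})}\le4z_{i+1}\sqrt{1+V_i}\;u_\alpha\qquad\text{for all }\alpha\in S .
\]
Lemma~\ref{lem:tail} therefore verifies the hypothesis of Lemma~\ref{lem:gauge} with
\[
\kappa=16z_{i+1}\sqrt{1+V_i},\qquad\beta=2e^{-K/8}.
\]
We have $8s\beta\le s^{-2}\le z_{i+1}$ by~\eqref{eq:LJ}.
So, for an absolute constant $C'$,
\[
V_{i+1}\le C'(\log s)\,z_{i+1}\sqrt{1+V_i}.
\]
The induction hypothesis gives $\sqrt{1+V_i}\le K^{3/2}(1+z_i)\le4K^{5/2}(1+z_{i+1})$.
Since $4C'\log s\le\sqrt K$, we conclude that $V_{i+1}\le K^3(z_{i+1}+z_{i+1}^2)$.
\end{proof}

\section{Proof of Lemma~\ref{lem:subspaces}}\label{sec:proof-subspaces}

The proof has three steps.
We first obtain a constant failure probability, on average over $\alpha$, after rescaling the rates.
We then reduce it to $O(1/K)$ for every $\alpha$, at the original rates.
Finally we replace the subspaces by ones that also satisfy (ii).

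\subsection{Dense Subspaces}\label{sec:dense}

For $\nu\in\R^S_{\ge0}$, fix a subspace $\mathcal H(\nu)\subseteq\Gamma$ that maximizes $\nu(H)-\dim H$.

\begin{lemma}[Properties of the maximizer]\label{lem:dense}
Let $H=\mathcal H(\nu)$, and let $U\subseteq\Gamma$ be any subspace.
\begin{enumerate}
\item[(a)] $\dim(H+U)-\dim U\le\nu(S\setminus U)$.
In particular, $\dim H\le|\nu|$.
\item[(b)] $\nu(S\setminus H)\le\nu(S\setminus U)+\dim U$.
\item[(c)] $\nu\big((H+U)\setminus H\big)\le\dim(H+U)-\dim H$.
\end{enumerate}
\end{lemma}
\begin{proof}
Compare the objective at $H$ with its values at $H\cap U$, $U$ and $H+U$, respectively.
For (a), also use $\dim(H+U)-\dim U=\dim H-\dim(H\cap U)$.
\end{proof}

By (c), the weight outside $H$ is spread over many independent directions.
This forces Poisson sums to be anticoncentrated.

\begin{lemma}[Anticoncentration]\label{lem:anti}
Let $\nu\in\R^S_{\ge0}$, $H=\mathcal H(K\nu)$ and $\delta=\nu(S\setminus H)$.
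Define $\tilde\nu_\alpha=\nu_\alpha$ for $\alpha\in H$, and $\tilde\nu_\alpha=\sqrt K\nu_\alpha$ for $\alpha\notin H$.
Then for every $y\in\Gamma$,
\[
p_{\tilde\nu}(y)\le\exp\big(-\sqrt K\delta+\delta/2\big).
\]
\end{lemma}
\begin{proof}
Let $\xi$ be uniform in $H^\perp\subseteq\F_2^n$.
By Fourier inversion,
\[
p_{\tilde\nu}(y)\le p_{\tilde\nu}(y+H)
=\E_\xi\Big[\chi_y(\xi)\exp\Big(-\sum_\alpha\tilde\nu_\alpha(1-\chi_\alpha(\xi))\Big)\Big]
\le e^{-\sqrt K\delta}\,\E_\xi\exp\Big(\sqrt K\sum_{\alpha\in S\setminus H}\nu_\alpha\chi_\alpha(\xi)\Big).
\]
Consider the matroid on $S\setminus H$ given by linear independence modulo $H$.
By Lemma~\ref{lem:dense}(c), the restriction of $K\nu$ to $S\setminus H$ satisfies the hypothesis of Theorem~\ref{thm:edmonds}.
So it equals a convex combination $\sum_Ia_I\one_I$ of independent sets, and $\sum_Ia_I|I|=K\delta$.
For each independent set $I$, the signs $(\chi_\alpha(\xi))_{\alpha\in I}$ are independent and uniform.
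H\"older's inequality now bounds the last expectation by
\[
\prod_I\Big(\E_\xi\exp\Big(K^{-1/2}\sum_{\alpha\in I}\chi_\alpha(\xi)\Big)\Big)^{a_I}
=\big(\cosh K^{-1/2}\big)^{K\delta}\le e^{\delta/2}.\qedhere
\]
\end{proof}

\subsection{Choosing a Scale}

\begin{lemma}[A good scale exists]\label{lem:scale}
Let $u$ be positive with $|u|\ge1$.
There are $\lambda\in[1,K]$ and subspaces $H(y)$, $y\in\Gamma$, such that for $Y\sim p_{\lambda u}$,
\[
\E[\dim H(Y)]\le K^2|u|,\qquad
\sum_\alpha u_\alpha\Pr[\alpha\notin H(Y+\alpha)]\le\frac{|u|}{16}.
\]
\end{lemma}
\begin{proof}
Fix $\lambda\in[1,K]$ for the moment.
Write $a=\lambda u$, $p=p_a$ and $m_\alpha=m_{a,\alpha}$, and let $Y\sim p$.
For $y\in\Gamma$, define
\[
\nu^y_\alpha=a_\alpha m_\alpha(y),\qquad H(y)=\mathcal H(K\nu^y),\qquad \delta(y)=\nu^y(S\setminus H(y)).
\]
By Lemma~\ref{lem:dense}(a) and Lemma~\ref{lem:ratio}(a),
\begin{equation}\label{eq:scale1}
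\E[\dim H(Y)]\le K\lambda|u|\le K^2|u|,\qquad
\E[\delta(Y)]=\lambda\sum_\alpha u_\alpha\Pr[\alpha\notin H(Y+\alpha)].
\end{equation}

Fix $y$, and let $\tilde\nu$ be obtained from $\nu^y$ as in Lemma~\ref{lem:anti}.
We change the Poisson rates from $a$ to $\tilde\nu$, then apply Jensen's inequality and Lemma~\ref{lem:ratio}(c):
\begin{align*}
\ln\frac{p_{\tilde\nu}(y)}{p(y)}
&=\ln\E\Big[\prod_\alpha(\tilde\nu_\alpha/a_\alpha)^{N_\alpha}e^{a_\alpha-\tilde\nu_\alpha}\,\Big|\,Y=y\Big]\\
&\ge\sum_\alpha\big(\nu^y_\alpha\ln(\tilde\nu_\alpha/a_\alpha)+a_\alpha-\tilde\nu_\alpha\big)\\
&=\sum_\alpha a_\alpha\big(m_\alpha(y)\ln m_\alpha(y)+1-m_\alpha(y)\big)+\frac{\delta(y)}2\ln K-(\sqrt K-1)\delta(y).
\end{align*}
Combining this with Lemma~\ref{lem:anti} and dropping a nonnegative term $\delta(y)/2$ on the left gives
\begin{equation}\label{eq:scale2}
\frac{\ln K}2\,\delta(y)\le-\ln p(y)-\sum_\alpha a_\alpha\big(m_\alpha(y)\ln m_\alpha(y)+1-m_\alpha(y)\big).
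\end{equation}

Let $h(\lambda)=-\sum_yp_{\lambda u}(y)\ln p_{\lambda u}(y)$ be the entropy of $Y$.
We have $\frac{\de}{\de\lambda}p_{\lambda u}(y)=\sum_\alpha u_\alpha\nabla_\alpha p_{\lambda u}(y)$, and therefore
\[
h'(\lambda)=\sum_\alpha u_\alpha\sum_y\big(p(y)-p(y+\alpha)\big)\ln p(y)=\sum_\alpha u_\alpha\E[m_\alpha(Y)\ln m_\alpha(Y)].
\]
Since $\E[m_\alpha(Y)]=1$, averaging~\eqref{eq:scale2} over $y=Y$ yields
\begin{equation}\label{eq:scale3}
\frac{\ln K}2\,\E[\delta(Y)]\le h(\lambda)-\lambda h'(\lambda).
\end{equation}

It remains to choose $\lambda$.
We have
\[
\int_1^K\frac{h(\lambda)-\lambda h'(\lambda)}{\lambda}\,\frac{\de\lambda}\lambda=h(1)-\frac{h(K)}K\le h(1).
\]
So some $\lambda\in[1,K]$ satisfies $h(\lambda)-\lambda h'(\lambda)\le\lambda h(1)/\ln K$.
A sample of $p_u$ is determined by the number of summands and the list of summands.
A nonnegative integer variable of mean $|u|\ge1$ has entropy at most $1+\ln(1+|u|)\le2|u|$.
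Hence $h(1)\le(2+\ln s)|u|$.
For this $\lambda$, \eqref{eq:scale1} and~\eqref{eq:scale3} give
\[
\sum_\alpha u_\alpha\Pr[\alpha\notin H(Y+\alpha)]\le\frac{2(2+\ln s)}{(\ln K)^2}\,|u|\le\frac{|u|}{16}.
\]
The last step holds for large $s$, because $(\log K)^2\ge\log s\,\log\log s$.
\end{proof}

\subsection{Reducing the Failure Probability}

\begin{lemma}[Amplification]\label{lem:amplify}
Let $w$ be positive with $|w|\ge1$, and let $Y\sim p_w$.
There is a random family of subspaces $(\mathbf H(y))_{y\in\Gamma}$, independent of $Y$, such that
\[
\E[\dim\mathbf H(Y)]\le K^4|w|,\qquad
\Pr[\alpha\notin\mathbf H(Y+\alpha)]\le\frac5K\quad\text{for every }\alpha\in S .
\]
\end{lemma}
\begin{proof}
For a probability vector $q$ on $S$, apply Lemma~\ref{lem:scale} to $u=Kw+K|w|q$, which has $|u|=2K|w|$.
We obtain rates $a^q=\lambda u\ge Kw$ and subspaces $H^q(y)$ such that, for $Y^q\sim p_{a^q}$,
\[
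\E[\dim H^q(Y^q)]\le2K^3|w|,\qquad\sum_\alpha q_\alpha\Pr[\alpha\notin H^q(Y^q+\alpha)]\le\frac18 .
\]
By Lemma~\ref{lem:halving}, there is a family $Q$ with $|Q|\le1+\log s$ such that each $\alpha$ has failure probability at most $1/4$ for some $q\in Q$.
Draw independent samples $Z^{q,j}\sim p_{a^q-w}$ for $q\in Q$ and $1\le j\le\log K$, and define
\[
\mathbf H(y)=\sum_{q\in Q}\sum_{j=1}^{\log K}H^q(y+Z^{q,j}).
\]
Each $Y+Z^{q,j}$ has law $p_{a^q}$.
So $\E[\dim\mathbf H(Y)]\le2K^3|w|\,(1+\log s)\log K\le K^4|w|$.

Now fix $\alpha$, and fix $q\in Q$ for which its failure probability is at most $1/4$.
Put
\[
\varphi(y)=\Pr\big[\alpha\notin H^q(y+Z^{q,1}+\alpha)\big],
\]
so that $\E[\varphi(Y)]\le1/4$.
Write $Y^q=Y^{(1)}+\dots+Y^{(K)}+Y''$, with independent summands and $Y^{(l)}\sim p_w$.
Let $X$ be the indicator of $\alpha\notin H^q(Y^q+\alpha)$.
Then $\E[X\mid Y^{(l)}]=\varphi(Y^{(l)})$ for each $l$.
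After centering, these are the projections of $X$ onto $K$ mutually orthogonal subspaces.
Hence $K\Var[\varphi(Y)]\le\Var[X]\le1/4$, and Chebyshev's inequality gives $\Pr[\varphi(Y)>1/2]\le4/K$.
Given $Y$, the $\log K$ trials for this $q$ are independent.
Therefore
\[
\Pr[\alpha\notin\mathbf H(Y+\alpha)]\le\E\big[\varphi(Y)^{\log K}\big]\le\frac4K+\frac1K.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:subspaces}]
Let $Y\sim p_w$.
For a probability vector $q$ on $S$ and $y\in\Gamma$, define
\[
\nu^{q,y}_\alpha=K^5|w|\,q_\alpha\,m_{w,\alpha}(y),\qquad G^q(y)=\mathcal H(\nu^{q,y}).
\]
Apply Lemma~\ref{lem:dense}(b) to $\nu^{q,Y}$, with $U=\mathbf H(Y)$ from Lemma~\ref{lem:amplify}, and take expectations.
By Lemma~\ref{lem:ratio}(a), the result is
\[
K^5|w|\sum_\alpha q_\alpha\Pr[\alpha\notin G^q(Y+\alpha)]
\le K^5|w|\sum_\alpha q_\alpha\Pr[\alpha\notin\mathbf H(Y+\alpha)]+\E[\dim\mathbf H(Y)]
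\le6K^4|w| .
\]
So the $q$-average of the failure probabilities of $G^q$ is at most $6/K$.
Let $Q$ be the family given by Lemma~\ref{lem:halving} with $\beta=6/K$, and set
\[
H_w(y)=\sum_{q\in Q}G^q(y),\qquad\omega=K^5|w|\sum_{q\in Q}q .
\]
Then $|\omega|\le(1+\log s)K^5|w|\le K^6|w|$, and (i) holds by the choice of $Q$.
For (ii), Lemma~\ref{lem:dense}(a) gives
\[
\dim(H_w(y)+U)-\dim U\le\sum_{q\in Q}\big(\dim(G^q(y)+U)-\dim U\big)
\le\sum_{q\in Q}\nu^{q,y}(S\setminus U)=\sum_{\alpha\in S\setminus U}\omega_\alpha m_{w,\alpha}(y).\qedhere
\]
\end{proof}

\end{document}
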